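\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{asB}{Assumption B}
\newtheorem*{asF}{Assumption F}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\begin{frontmatter}

\title{Existence of calibrated local stochastic volatility models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calibrating a local stochastic volatility model to all European option prices leads to a McKean--Vlasov equation with a conditional expectation in its diffusion coefficient. A strong solution is constructed on every finite time horizon. The variance process is bounded above and away from zero, but its range is otherwise arbitrary, and it may be non-Markovian, rough and correlated with the price. The solution is a limit of models that feed the pricing error back into the volatility. Compactness follows from Fourier estimates for occupation time functionals and from an entropy inequality obtained by freezing the variance.
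\end{abstract}

\begin{keyword}
local stochastic volatility \sep McKean--Vlasov equation \sep occupation time \sep rough volatility \sep entropy

\MSC 60H10 \sep 91G20 \sep 35Q84
\end{keyword}

\end{frontmatter}

\section{Introduction}

Fix $T>0$, a Brownian motion $W$ and a positive adapted process $V=(V_t)_{0\le t\le T}$. In a \emph{local stochastic volatility model} the logarithm $X$ of a discounted price $S=e^X$ follows
\begin{equation}\label{eq:X}
dX_t=-\tfrac12V_te^{L(t,X_t)}dt+\sqrt{V_te^{L(t,X_t)}}\,dW_t,\qquad X_0=0.
\end{equation}
The variance process $V$ is given, while the \emph{leverage function} $e^{L/2}$ is free. The market prices of European options are encoded in the marginal laws of Dupire's local volatility model \cite{Dupire}
\begin{equation}\label{eq:Y}
dY_t=-\tfrac12\sigma^2(t,Y_t)dt+\sigma(t,Y_t)dW_t,\qquad Y_0=0,
\end{equation}
and \eqref{eq:X} is called \emph{calibrated} if $X_t$ and $Y_t$ have the same law for every $t$. Gy\"ongy's mimicking theorem \cite{Gyongy} suggests the choice
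\begin{equation}\label{eq:lev}
e^{L(t,x)}=\frac{\sigma^2(t,x)}{\E[V_t|X_t=x]},
\end{equation}
which turns \eqref{eq:X} into the McKean--Vlasov equation
\begin{equation}\label{eq:MV}
dS_t=\sigma(t,\log S_t)\,S_t\,\frac{\sqrt{V_t}}{\sqrt{\E[V_t|S_t]}}\,dW_t,\qquad S_0=1.
\end{equation}
This equation is solved numerically as a matter of routine, cf. \cite{Lipton,GHL}. Whether it has a solution is a well-known open problem, see \cite{GHL,JZ,LSZ,FJWZ}. The obstacle is that conditional expectations are not continuous under weak convergence, and that here they enter the term of highest order.

Several special cases are understood. Abergel and Tachet \cite{AT} solve a version of the forward equation for short times and nearly constant variance. Jourdain and Zhou \cite{JZ} obtain weak solutions when $V$ is a jump process with finitely many values, under a condition on these values. Mustapha \cite{Mustapha} proves strong well-posedness for finitely many values in a small range. Lacker, Shkolnikov and Zhang \cite{LSZ} construct stationary solutions of a related system with independent noises, and Djete \cite{Djete} treats a diffusion factor for a restricted choice of its parameters. Regularised and time-discrete versions of \eqref{eq:MV} are studied in \cite{BBBS,FJWZ}. The existence results just quoted all rely on a Markovian variance factor.

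We show that \eqref{eq:MV} has a strong solution, and that this solution is calibrated, for every horizon $T$. The variance is assumed to be bounded above and below, with no smallness condition on its range. It need not be Markovian or a semimartingale, and any correlation $|\rho|<1$ with the price is allowed. In particular, truncated rough volatility models are covered. We are not aware of an earlier result of this generality, even for a variance process independent of $W$.

The quadratic variation of $X$ is an occupation time functional of a non-Markovian It\^o process, with an integrand $e^L$ whose regularity is unknown in advance. For such functionals Altmeyer \cite{Altmeyer} separates the integrand from the process in the Fourier domain, so that only Sobolev regularity is needed, and then freezes the coefficients of the process on windows adapted to the frequency, building on the one-step approximation of Fournier and Printems \cite{FP}. Fourier estimates also appear in the reduction of our problem to a Sobolev bound for $L$. We borrow the idea of freezing: on windows given by stopping times it produces an almost closed system for the marginals. Two further ingredients are needed, an entropy inequality for this system and an approximation of \eqref{eq:MV} that is compatible with it. Entropy methods are a standard tool for cross-diffusion systems \cite{Jungel}, and Sobolev estimates for the density reweighted by the conditional expectation were used in the stationary case in \cite{LSZ}.

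Section \ref{sec:approx} introduces the approximating models and bounds their pricing error. The existence theorem is stated and discussed in Section \ref{sec:exact}. All proofs are given in Section \ref{sec:proofs}.

The following notation is used throughout. For functions of $(t,x)$, a prime denotes $\partial_x$ and a dot denotes $\partial_t$. The norm of $L^2(\R)$ is $\norm\cdot$, and $\iint f=\int_0^T\int_\R f(t,x)\,dx\,dt$. The Fourier transform is $\cF f(u)=\int f(x)e^{iux}dx$. Positive constants $c,C$ may vary between lines. They depend only on the data in Assumptions B and F below and on $T$, unless a subscript indicates otherwise.

\section{Approximate calibration}\label{sec:approx}

Let $(\cG_t)_{0\le t\le T}$ be a filtration satisfying the usual conditions, let $B$ be a $(\cG_t)$-Brownian motion and let $B^\perp$ be a Brownian motion independent of $\cG_T$. Stochastic integrals refer to the filtration generated by $(\cG_t)$ and $B^\perp$.

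\begin{asB}
We have $W=\rho B+\sqrt{1-\rho^2}B^\perp$ with $|\rho|<1$. The process $V$ is c\`adl\`ag, $(\cG_t)$-adapted and takes values in $[v_-,v_+]\subset(0,\infty)$. The function $\sigma:[0,T]\times\R\to[\sigma_-,\sigma_+]\subset(0,\infty)$ is measurable, and Lipschitz in $x$ uniformly in $t$.
\end{asB}

The filtration $(\cG_t)$ may carry any number of further noises, so multi-factor models are included. For a process $X$ let
\[
P^X(t,x)=\E\big[(1-e^{X_t-x})^+\big]
\]
be the price of the put with maturity $t$ and strike $e^x$, divided by the strike. The function $P^X(t,\cdot)$ determines the law of $X_t$. For $\eps>0$ let $X^\eps$ solve \eqref{eq:X} with $L$ replaced by
\begin{equation}\label{eq:feedback}
L^\eps(t,x)=\frac{P^Y(t,x)-P^{X^\eps}(t,x)}{\eps}.
\end{equation}
The volatility is thus raised at those strikes where the model underprices the put. Set
\[
K=\log\max\big(\sigma_+^2/v_-,\ v_+/\sigma_-^2\big).
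\]

\begin{thm}\label{thm:approx}
Under Assumption B the system \eqref{eq:X}, \eqref{eq:feedback} has a unique strong solution for every $\eps>0$, and $|L^\eps|\le K$. In particular,
\[
\sup_{0\le t\le T,\ x\in\R}\big|P^{X^\eps}(t,x)-P^Y(t,x)\big|\le K\eps .
\]
\end{thm}

No conditional expectation appears in \eqref{eq:feedback}. It emerges only in the limit $\eps\to0$.

\section{Exact calibration}\label{sec:exact}

A small pricing error does not by itself yield a calibrated model. The functions $L^\eps$ could oscillate faster and faster, and a limit of $X^\eps$ would then not have to be of the form \eqref{eq:X}. To exclude this we approximate $V$ by a piecewise constant process. For $\eta>0$ define
\[
\tau_0=0,\qquad \tau_{k+1}=\inf\{t>\tau_k:|V_t-V_{\tau_k}|>\eta\},\qquad N_\eta=\max\{k:\tau_k\le T\}.
\]

\begin{asF}
$\E[N_\eta]<\infty$ for every $\eta>0$.
\end{asF}

\begin{example}
If $V$ has $\alpha$-H\"older paths for some $\alpha>0$, with H\"older constant $\Lambda$, then $N_\eta\le T(\Lambda/\eta)^{1/\alpha}$. Assumption F therefore holds if $\Lambda$ has moments of all orders. This covers $V_t=F(Z_t)$ with a Lipschitz function $F$ taking values in $[v_-,v_+]$, where $Z$ is an It\^o process with bounded coefficients, a multi-dimensional Ornstein--Uhlenbeck process, or
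\[
Z_t=\int_0^t(t-s)^{H-1/2}dB_s,\qquad 0<H<1 .
\]
It also holds for a Markov chain with finitely many states, since $N_\eta$ is at most the number of its jumps.
\end{example}

Let $q=q(t,x)$ be the density of $Y_t$. It is continuous and positive on $(0,T]\times\R$ by Lemma \ref{lem:q} below. The main result is the following.

\begin{thm}\label{thm:main}
Under Assumptions B and F there are a measurable function $L$ with $|L|\le K$ and a solution $X$ of \eqref{eq:X}, adapted to the completed filtration of $(W,V)$, with the following properties.
\begin{enumerate}
\item[(i)] $X_t$ and $Y_t$ have the same law for all $0\le t\le T$.
\item[(ii)] The identity \eqref{eq:lev} holds for almost all $(t,x)$, so $S=e^X$ solves \eqref{eq:MV}.
\item[(iii)] $\iint t\,(L')^2q<\infty$, and pathwise uniqueness holds for \eqref{eq:X} with this $L$.
\end{enumerate}
Every sequence $\eps\to0$ has a subsequence along which, for such a pair $(L,X)$, we have $L^\eps\to L$ locally in $L^2$ and $\E[\sup_{t\le T}|e^{X^\eps_t}-e^{X_t}|^2]\to0$.
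\end{thm}

It rests on a Sobolev bound that is uniform in $\eps$.

\begin{thm}\label{thm:grad}
Under Assumptions B and F we have
\[
\sup_{\eps>0}\iint t\,\big((L^\eps)'\big)^2q<\infty .
\]
\end{thm}

\begin{rem}[Role of freezing]
The following formal computation explains the proof. Suppose that $V$ is constant in time with values $v_i$, let $p_i$ be the density of $X_t$ on $\{V=v_i\}$ and put $w=\sum_iv_ie^Lp_i$. Up to terms of lower order,
\[
2\frac{d}{dt}\sum_i\int p_i\log p_i\,dx=-\sum_i\int v_ie^Lp_i\Big(\frac{p_i'}{p_i}+L'\Big)^2dx+\int L'w'\,dx .
\]
In a calibrated model $w=\sigma^2q$ and $\sum_ip_i=q$ are known functions. The first term on the right then controls $\int(L')^2q$, and the second is only linear in $L'$. For general $V$ one may condition on $\cG_T$ instead, but correlation then adds a term of order $\rho^2\int(L')^2q$ with the wrong sign. We therefore use this second estimate only to bound the error made by freezing $V$, where it is multiplied by $\eta^2$.
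\end{rem}

\begin{rem}[Questions left open]
We do not prove that the calibrating function $L$ is unique. The case $|\rho|=1$ is not covered, and neither are unbounded or degenerate variance processes such as the untruncated Heston model.
\end{rem}

\section{Proofs}\label{sec:proofs}

Assumption B is in force throughout. Call $L$ \emph{admissible} if it is measurable, $|L|\le K$, and $L$ is Lipschitz in $x$ uniformly in $t$. Constants without subscript never depend on the Lipschitz constant of $L$. For admissible $L$ let $X$ be the unique solution of \eqref{eq:X}, and write
\[
a(t,x)=V_te^{L(t,x)},\qquad D=L'.
\]
Let $\mu_t$ be the conditional law of $X_t$ given $\cG_T$. It is $\cG_t$-measurable, because $B^\perp$ is independent of $\cG_T$. The results of Sections \ref{sec:fourier} and \ref{sec:cond} hold for any values of $K$ and $v_\pm$, with constants depending on them.

\subsection{Occupation time functionals in the Fourier domain}\label{sec:fourier}

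The first lemma is a conditional form of Krylov's estimate \cite{Krylov} in dimension one.

\begin{lem}\label{lem:occ}
For admissible $L$ the measure $\mu_t$ has a density $p(t,\cdot)$ for almost all $(t,\omega)$, and $\E\iint p^2\le C$. In particular, for measurable $f$,
\begin{equation}\label{eq:occ}
\E\int_0^T|f(t,X_t)|\,dt\le C\Big(\iint f^2\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\tilde X$ solve \eqref{eq:X} with $B^\perp$ replaced by an independent copy, and put $Z=X-\tilde X$. Given $\cG_T$, the processes $X$ and $\tilde X$ are independent and equal in law, so $\E[e^{iuZ_t}]=\E[|\cF\mu_t(u)|^2]$. The process $Z$ has bounded coefficients. With $a_t=a(t,X_t)$ and $\tilde a_t=a(t,\tilde X_t)$,
\[
\frac{d\langle Z\rangle_t}{dt}=a_t+\tilde a_t-2\rho^2\sqrt{a_t\tilde a_t}\ge(1-\rho^2)(a_t+\tilde a_t)\ge c .
\]
Let $n_\delta$ be the $N(0,\delta)$-density. Apply It\^o's formula to $\Phi(Z_t)$, where $\Phi''=n_\delta$ and $\Phi(0)=\Phi'(0)=0$, so that $|\Phi'|\le1$. Together with Fourier inversion this gives
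\[
\frac1{2\pi}\int_0^T\int_\R\E[|\cF\mu_t(u)|^2]e^{-\delta u^2/2}du\,dt=\E\int_0^Tn_\delta(Z_t)\,dt\le C .
\]
Let $\delta\to0$ and use the Plancherel theorem. The Cauchy--Schwarz inequality then yields \eqref{eq:occ}.
\end{proof}

Define
\[
m=\E[p],\qquad g=\E[Vp],\qquad w=\E[ap]=e^Lg .
\]
Thus $m$ is the density of $X_t$, and $\iint fg=\E\int_0^TV_tf(t,X_t)dt$ for bounded $f$. The next lemma will let us pass to the limit in this functional when $f$ ranges over a bounded set in $L^2([0,T];H^1(\R))$.

\begin{lem}\label{lem:compact}
The functions $g$ belonging to admissible $L$ form a relatively compact subset of $L^2([0,T];H^{-1}(\R))$.
\end{lem}

\begin{proof}
The function $\cF g(t,u)=\E[V_te^{iuX_t}]$ is defined for all $t$. It is bounded and Lipschitz in $u$, uniformly in $t$ and $L$, and
\[
|\cF g(t,u)-\cF g(s,u)|\le\E|V_t-V_s|+C|u||t-s|^{1/2}.
\]
For frequencies $|u|\le R$ freeze time on the grid of mesh $h=R^{-4}$. That is, with $t_h=h\lfloor t/h\rfloor$, put $G_R(t,u)=\mathbf 1_{\{|u|\le R\}}\cF g(t_h,u)$. Then
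\[
\int_0^T\int_\R\frac{|\cF g-G_R|^2}{1+u^2}\,du\,dt\le\frac CR+C\int_0^T\big(\E|V_t-V_{t_h}|\big)^2dt+CR^2h .
\]
The right-hand side does not depend on $L$, and it tends to zero as $R\to\infty$ because $V$ is bounded and c\`adl\`ag. For fixed $R$ only finitely many times $t_h$ occur, so the functions $G_R$ form a relatively compact set by the Arzel\`a--Ascoli theorem. The set in question is therefore totally bounded.
\end{proof}

\subsection{The conditional density}\label{sec:cond}

We work with mollified conditional laws, as in \cite{KX}. Let $\varphi$ be a smooth probability density supported in $[-1,1]$. For $0<\delta\le1$ a superscript $\delta$ denotes convolution in $x$ with $\varphi_\delta=\delta^{-1}\varphi(\cdot/\delta)$, and $p^\delta(t,\cdot)=\mu_t*\varphi_\delta$ for all $t$.

Apply It\^o's formula to $\varphi_\delta(x-X_t)$ and condition on $\cG_T$. The integral with respect to $B^\perp$ disappears, while conditioning commutes with the integral with respect to $B$. Hence, for every $x$,
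\begin{equation}\label{eq:spde}
dp^\delta=\tfrac12\big(((ap)^\delta)'+(ap)^\delta\big)'dt-\rho\,((\sqrt a\,p)^\delta)'\,dB_t .
\end{equation}
For fixed $\delta$ all terms are bounded in $L^1(\R)\cap L^\infty(\R)$, together with their $x$-derivatives. If $\beta\in C^2([0,\infty))$ and $\beta(0)=0$, then It\^o's formula and an integration by parts show that $H(t)=\E\int\beta(p^\delta)dx$ satisfies
\begin{equation}\label{eq:ito}
2\dot H=\E\int\beta''(p^\delta)\Big[-(p^\delta)'\big(((ap)^\delta)'+(ap)^\delta\big)+\rho^2\big(((\sqrt a\,p)^\delta)'\big)^2\Big]dx .
\end{equation}

As a regularised entropy we use, for $0<\kappa\le1$,
\[
\beta_\kappa(z)=z\log(z+\kappa)+\kappa\log(1+z/\kappa).
\]
It satisfies $\beta_\kappa'(z)=1+\log(z+\kappa)$ and $z\log z\le\beta_\kappa(z)\le z+z^2$. If $f_1,\dots,f_n\ge0$ add up to a probability density $f$, then Gibbs' inequality with the reference density $e^{-|x|}/(2n)$ gives
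\begin{equation}\label{eq:entropy}
-\log(2n)-\int|x|f\,dx\le\sum_{i=1}^n\int\beta_\kappa(f_i)\,dx\le1+\norm f^2 .
\end{equation}
Finally, put
\[
\sD=\iint t\,D^2m,\qquad \sI=\iint t\,\frac{(m'+Dm)^2}{m},
\]
with the convention $0/0=0$. Note that $\sD<\infty$ for admissible $L$.

\begin{lem}\label{lem:fisher}
For admissible $L$ we have $\E\iint t\,(p')^2<\infty$ and
\[
\E\iint t\,\frac{(p')^2}{p}\le C(1+\sD).
\]
\end{lem}

\begin{proof}
For a bounded Lipschitz function $b$ and $f\in L^2(\R)$,
\[
((bf)^\delta)'(x)-b(x)(f^\delta)'(x)=\int\varphi_\delta'(x-y)\big(b(y)-b(x)\big)f(y)\,dy,
\]
and by Young's inequality this has $L^2$-norm at most $C\,\mathrm{Lip}(b)\norm f$. Use this with $b=a$ and $b=\sqrt a$ in \eqref{eq:ito} for $\beta(z)=z^2$. Since $(1-\rho^2)a\ge c$, we obtain
\[
\dot H\le-c\,\E\norm{(p^\delta)'}^2+C_L\E\norm p^2 .
\]
By Lemma \ref{lem:occ}, $\int_0^Tt\dot H\,dt=TH(T)-\int_0^TH\,dt\ge-C$. Letting $\delta\to0$ proves the first claim.

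Now take $\beta=\beta_\kappa$. By \eqref{eq:entropy} with $n=1$, Lemma \ref{lem:occ} and $\E|X_T|\le C$, we again have $\int_0^Tt\dot H\,dt\ge-C$, uniformly in $\delta$ and $\kappa$. The functions $p$, $ap$ and $\sqrt a\,p$ belong to $L^2(t\,dt\,d\P;H^1(\R))$, and $\beta_\kappa''(z)=(z+\kappa)^{-1}$ is bounded. We can therefore let $\delta\to0$ in \eqref{eq:ito} and find
\[
\E\iint\frac{t\,a}{p+\kappa}\Big[p'(p'+Dp+p)-\rho^2\big(p'+\tfrac12Dp\big)^2\Big]\le C .
\]
The bracket is at least $\frac12(1-\rho^2)(p')^2-C(1+D^2)p^2$. The second claim follows by monotone convergence as $\kappa\to0$.
\end{proof}

\begin{lem}\label{lem:q}
The density $q$ of $Y_t$ satisfies
\[
\iint q^2+\iint t\,(q')^2+\iint t\,\frac{(q')^2}{q}<\infty,
\]
and it has a continuous, strictly positive version on $(0,T]\times\R$.
\end{lem}

\begin{proof}
Apply Lemmas \ref{lem:occ} and \ref{lem:fisher} with $V\equiv1$ and $L=\log\sigma^2$, and use $(m')^2/m\le\E[(p')^2/p]$. This gives the bounds. Extend $\sigma$ beyond time $T$. Then $q$ is a non-negative local weak solution of
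\[
2\dot q=\big(\sigma^2q'+((\sigma^2)'+\sigma^2)q\big)',
\]
a uniformly parabolic equation in divergence form with bounded measurable coefficients. Such solutions are locally H\"older continuous and satisfy the parabolic Harnack inequality \cite{AS}. A zero of $q$ would thus force $q$ to vanish at all earlier positive times, contradicting $\int q\,dx=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

The payoff $(1-e^{y-x})^+$ takes values in $[0,1]$ and is $1$-Lipschitz in $x$ and in $y$. The coefficients of \eqref{eq:X}, \eqref{eq:feedback} are therefore bounded, Lipschitz in the state, and Lipschitz in the law of $X^\eps_t$ for the Wasserstein distance. The usual Picard iteration, cf. \cite{Sznitman}, gives a unique solution, which is adapted to the completed filtration of $(W,V)$. Lemma \ref{lem:occ} applies to it with $1/\eps$ in place of $K$.

Put $U=P^Y-P^{X^\eps}=\eps L^\eps$. We have $P^{X^\eps}=m*k$ with $k(x)=(1-e^{-x})^+$, and $k''+k'$ is the Dirac mass at zero. For a test function $\chi$, the function $\psi(y)=\int\chi(x)k(x-y)dx$ solves $\psi''-\psi'=\chi$. It\^o's formula for $\psi(X^\eps_t)$ thus shows $2\dot P^{X^\eps}=w$. In the same way $2\dot P^Y=\sigma^2q$. Consequently,
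\begin{equation}\label{eq:U}
U''+U'=q-m,\qquad 2\dot U=\sigma^2q-w,\qquad U(0,\cdot)=0 .
\end{equation}
The right-hand sides are square integrable on $[0,T]\times\R$, and so is $U'=(q-m)*k'$ because $k'\in L^1(\R)$. Hence $U$ belongs to $H^1([0,T];L^2(\R))$ and to $L^2([0,T];H^2(\R))$.

On $\{U>\eps K\}$ we have $w\ge v_-e^Km\ge\sigma^2m$, so $2\dot U\le\sigma^2(U''+U')$ there. For $Z=(U-\eps K)^+$ it follows that
\begin{align*}
\frac d{dt}\norm Z^2&\le\int\sigma^2Z(U''+U')\,dx\\
&=-\int\sigma^2(Z')^2dx+\int\big(\sigma^2-(\sigma^2)'\big)ZZ'\,dx\le C\norm Z^2 .
\end{align*}
Gronwall's lemma gives $Z=0$. On $\{U<-\eps K\}$ we have $w\le v_+e^{-K}m\le\sigma^2m$, and the same argument applies to $-U$. Therefore $|L^\eps|\le K$. In particular, $L^\eps$ is admissible. \qed

\subsection{Proof of Theorem \ref{thm:grad}}

From now on Assumption F is also in force.

\subsubsection{Freezing the variance}

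The next inequality holds for every admissible $L$, whether or not it comes from \eqref{eq:feedback}. The essential point is that the coefficient of $\sD$ can be made arbitrarily small.

\begin{prop}\label{prop:frozen}
For admissible $L$ and $0<\eta<1$,
\[
c\,\sI\le\iint t\,Dw'+C\eta^2\,\sD+C\,\sD^{1/2}+C_\eta ,
\]
where $c$ and $C$ do not depend on $\eta$, and no constant depends on $L$.
\end{prop}

\begin{proof}
\emph{Step 1: the weights.} Let $v_1,\dots,v_n$ be an $\eta$-net in $[v_-,v_+]$. For $\tau_k\le t<\tau_{k+1}$ let $\iota_t$ be the smallest index with $|V_{\tau_k}-v_{\iota_t}|\le\eta$. Then $|V_t-v_{\iota_t}|\le2\eta$. For $h>0$ define
\[
\bar\theta_i(t)=\frac{\eta^2}n+(1-\eta^2)\mathbf 1_{\{\iota_t=i\}},\qquad \theta_i(t)=\frac1h\int_{t-h}^t\bar\theta_i(s\vee0)\,ds .
\]
The processes $\theta_i$ are $(\cG_t)$-adapted and Lipschitz in time, and
\begin{equation}\label{eq:theta}
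\sum_i\theta_i=1,\qquad\theta_i\ge\frac{\eta^2}n,\qquad\sum_i\int_0^T|\dot\theta_i|\,dt\le2N_\eta .
\end{equation}
Moreover, $\sum_i\bar\theta_i(V-v_i)^2\le C\eta^2$, and $\theta_i\to\bar\theta_i$ for almost all $(t,\omega)$ as $h\to0$. By Lemma \ref{lem:fisher} and dominated convergence we can choose $h$, depending on $L$, such that
\begin{equation}\label{eq:error}
\E\iint t\sum_i\theta_i(V-v_i)^2\frac{(p'+Dp)^2}{p}\le C\eta^2(1+\sD).
\end{equation}
No constant below depends on $h$.

\emph{Step 2: the entropy balance.} Put $p_i=\E[\theta_ip]$ and $w_i=\E[\theta_iap]$. Then $\sum_ip_i=m$, $\sum_iw_i=w$ and $\eta^2m/n\le p_i\le m$. Since $\theta_i$ has no covariation with $B$, the product rule and \eqref{eq:spde} give
\[
\dot p_i^\delta=\tfrac12\big((w_i^\delta)'+w_i^\delta\big)'+\E[\dot\theta_ip^\delta].
\]
Let $H(t)=\sum_i\int\beta_\kappa(p_i^\delta)dx$. Using $\sum_i\dot\theta_i=0$, we obtain
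\[
2\dot H=-\sum_i\int\frac{(p_i^\delta)'\big((w_i^\delta)'+w_i^\delta\big)}{p_i^\delta+\kappa}\,dx+2\sum_i\int\E[\dot\theta_ip^\delta]\log\frac{p_i^\delta+\kappa}{m^\delta+\kappa}\,dx .
\]
The logarithm is bounded in absolute value by $\log(n/\eta^2)$. By \eqref{eq:theta}, the last term contributes at most $4T\log(n/\eta^2)\E[N_\eta]$ to $2\int_0^Tt\dot H\,dt$. On the other hand, $\int_0^Tt\dot H\,dt\ge-C_\eta$ by \eqref{eq:entropy} and Lemma \ref{lem:occ}.

Let first $\delta\to0$, as in the proof of Lemma \ref{lem:fisher}, and then $\kappa\to0$. The second limit is justified by dominated convergence. Indeed, by the Cauchy--Schwarz inequality
\[
\frac{(p_i')^2+(w_i')^2+w_i^2}{p_i}\le C\,\E\Big[\frac{(p')^2}p+(1+D^2)p\Big],
\]
which is integrable against $t\,dx\,dt$. We arrive at
\begin{equation}\label{eq:balance}
\iint t\sum_i\frac{p_i'}{p_i}(w_i'+w_i)\le C_\eta .
\end{equation}

\emph{Step 3: comparison with the frozen flux.} The integrands below vanish almost everywhere on $\{m=0\}$. On $\{m>0\}$ put $\zeta_i=p_i'/p_i+D$. Replacing $V$ by $v_i$ in $w_i'=e^L\E[\theta_iV(p'+Dp)]$ yields
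\[
w_i'=v_ie^Lp_i\zeta_i+r_i,\qquad r_i=e^L\E[\theta_i(V-v_i)(p'+Dp)] .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:error},
\[
\iint t\sum_i\frac{r_i^2}{p_i}\le C\eta^2(1+\sD).
\]
Since $D$ does not depend on $i$ and $w_i\le Cp_i$, Young's inequality shows
\begin{align*}
\sum_i\frac{p_i'}{p_i}(w_i'+w_i)&=\sum_iv_ie^Lp_i\zeta_i^2+\sum_i\zeta_i(r_i+w_i)-Dw'-Dw\\
&\ge c\sum_ip_i\zeta_i^2-C\sum_i\frac{r_i^2}{p_i}-C(1+|D|)m-Dw' .
\end{align*}
Finally, $\sum_ip_i\zeta_i=m'+Dm$, so $\sum_ip_i\zeta_i^2\ge(m'+Dm)^2/m$. Insert these bounds into \eqref{eq:balance} and use $\iint t|D|m\le C\sD^{1/2}$.
\end{proof}

\subsubsection{The feedback terms}

Now let $L=L^\eps$. In terms of $D$, the identities \eqref{eq:U} read
\begin{equation}\label{eq:D}
\eps(D'+D)=q-m,\qquad 2\eps\dot D=(\sigma^2q-w)' .
\end{equation}
The next lemma shows that the errors caused by $\eps>0$ are either bounded or have a favourable sign.

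\begin{lem}\label{lem:feedback}
Uniformly in $\eps>0$,
\begin{enumerate}
\item[(i)] $\iint t\,D^2q\le C(1+\sD)$,
\item[(ii)] $-\iint t\,Dm'\le C(1+\sD)^{1/2}$,
\item[(iii)] $\iint t\,Dw'\le C(1+\sD)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For almost every $t$ we have $L(t,\cdot)\in H^2(\R)$ and $m(t,\cdot),q(t,\cdot)\in H^1(\R)$, which justifies the integrations by parts below. Multiplying the first identity in \eqref{eq:D} by $L$ gives
\begin{equation}\label{eq:epsD}
\eps\norm D^2=\int L(m-q)\,dx\le2K .
\end{equation}

(i). Multiply the same identity by $e^LD^2$. Since $D-D^2/3\le1$,
\[
\int e^LD^2(q-m)\,dx=\eps\int e^L\big(D^3-\tfrac13D^4\big)dx\le\eps e^K\norm D^2\le C .
\]
The claim follows from $|L|\le K$. Together with Lemma \ref{lem:q} and the Cauchy--Schwarz inequality it implies
\begin{equation}\label{eq:market}
\iint t\,|D|\big(|q'|+|(\sigma^2q)'|\big)\le C(1+\sD)^{1/2}.
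\end{equation}

(ii). Again by \eqref{eq:D},
\[
\int D(m-q)'dx=\eps\int D'(D'+D)\,dx=\eps\norm{D'}^2\ge0 .
\]
Hence $-\iint tDm'\le-\iint tDq'$, and \eqref{eq:market} applies.

(iii). By Lemmas \ref{lem:fisher} and \ref{lem:q}, $\dot D$ is square integrable against $t\,dx\,dt$. Thus $\norm D^2$ is locally absolutely continuous on $(0,T]$, and the second identity in \eqref{eq:D} gives
\begin{align*}
\iint t\,Dw'&=\iint t\,D(\sigma^2q)'-\eps\int_0^Tt\,\frac d{dt}\norm D^2dt\\
&\le\iint t\,D(\sigma^2q)'+\eps\int_0^T\norm D^2dt .
\end{align*}
Conclude by \eqref{eq:market} and \eqref{eq:epsD}.
\end{proof}

We can now finish the proof of Theorem \ref{thm:grad}. By Lemma \ref{lem:feedback}(ii),
\[
\sD=\iint t\,D(m'+Dm)-\iint t\,Dm'\le(\sD\,\sI)^{1/2}+C(1+\sD)^{1/2}.
\]
Since $\sD<\infty$, this implies $\sD\le2\sI+C$. Proposition \ref{prop:frozen} and Lemma \ref{lem:feedback}(iii) then show
\[
\sD\le C\eta^2\sD+C(1+\sD)^{1/2}+C_\eta .
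\]
Fix $\eta$ with $C\eta^2\le1/2$. It follows that $\sD$ is bounded uniformly in $\eps$, and Lemma \ref{lem:feedback}(i) gives the theorem. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Write $m^\eps,g^\eps$ for the functions $m,g$ that belong to $L^\eps$, and fix a sequence $\eps\to0$.

\subsubsection{Convergence of the leverage functions}

By Lemmas \ref{lem:occ} and \ref{lem:compact} there is a subsequence along which $g^\eps$ converges to some $g$, weakly in $L^2([0,T]\times\R)$ and strongly in $L^2([0,T];H^{-1}(\R))$. By \eqref{eq:U} and $|U|\le K\eps$ we have $m^\eps\to q$ in the sense of distributions. Since $v_-m^\eps\le g^\eps\le v_+m^\eps$, it follows that $v_-q\le g\le v_+q$. Define $L$ by
\begin{equation}\label{eq:defL}
e^L=\sigma^2q/g .
\end{equation}
Then $|L|\le K$. We show $L^\eps\to L$ by a monotonicity argument of Minty type.

Let $\chi\ge0$ be smooth with compact support in $(0,T)\times\R$, and let $j\in\{0,1\}$. By \eqref{eq:U},
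\[
\iint\chi\,(L^\eps)^j\big(\sigma^2q-e^{L^\eps}g^\eps\big)=-\frac{2\eps}{j+1}\iint\dot\chi\,(L^\eps)^{j+1}\longrightarrow0 .
\]
The functions $\chi(L^\eps)^je^{L^\eps}$ are bounded in $L^2([0,T];H^1(\R))$ by Theorem \ref{thm:grad} and the positivity of $q$. We may therefore replace $g^\eps$ by $g$ on the left and obtain
\begin{equation}\label{eq:minty}
\iint\chi\,(L^\eps)^j\big(e^L-e^{L^\eps}\big)g\longrightarrow0,\qquad j=0,1 .
\end{equation}
For $j=0$ this remains true with $\chi L$ in place of $\chi$, by approximating $\chi L$ in $L^2$ with test functions. Subtracting the case $j=1$ gives
\[
\iint\chi\,(L-L^\eps)\big(e^L-e^{L^\eps}\big)g\longrightarrow0 .
\]
The integrand is at least $c\chi q(L-L^\eps)^2$. As all functions are bounded by $K$, we conclude that $L^\eps\to L$ in $L^r([0,T]\times[-R,R])$ for all finite $r$ and $R$.

Weak lower semicontinuity and Theorem \ref{thm:grad} give $\iint t(L')^2q<\infty$. We choose a measurable version of $L$ with $|L|\le K$ that is continuous in $x$ for almost every $t$. For such $t$ and $|x|,|y|\le R$,
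\begin{equation}\label{eq:holder}
|L(t,x)-L(t,y)|^2\le\lambda_R(t)|x-y|,\qquad\lambda_R(t)=1+\int_{-R}^R(L')^2dx,
\end{equation}
and $\lambda_R$ is integrable on $[s,T]$ for every $s>0$.

\subsubsection{Convergence of the prices}

The processes $S^\eps=e^{X^\eps}$ are martingales with
\[
dS^\eps_t=\sqrt{V_t}\,S^\eps_t\,e^{L^\eps(t,X^\eps_t)/2}\,dW_t,\qquad \E\Big[\sup_{t\le T}\big((S_t^\eps)^4+|X_t^\eps|\big)\Big]\le C .
\]
We use the functions of Yamada and Watanabe \cite{YW}. For $n\ge1$ there is $\psi_n\in C^2(\R)$ with bounded second derivative such that
\[
|z|-\frac1n\le\psi_n(z)\le|z|,\qquad|\psi_n'|\le1,\qquad0\le\psi_n''(z)\le\frac2{n|z|}.
\]
Take $\eps,\tilde\eps$ from the subsequence and put $Z=S^\eps-S^{\tilde\eps}$. For $0<s<T$ and $R\ge1$ let
\[
\tau=T\wedge\inf\{t\ge s:|X_t^\eps|\vee|X_t^{\tilde\eps}|\ge R\}.
\]
By \eqref{eq:holder}, for almost every $t\in(s,\tau)$,
\[
\frac{d\langle Z\rangle_t}{dt}\le C_R\Big(\lambda_R(t)|Z_t|+|L^\eps-L|^2(t,X^\eps_t)+|L^{\tilde\eps}-L|^2(t,X^{\tilde\eps}_t)\Big).
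\]
The expected integrals of the last two terms over $(s,\tau)$ tend to zero, by the occupation time bound \eqref{eq:occ} and the local convergence $L^\eps\to L$ in $L^4$. It\^o's formula for $\psi_n(Z)$ and $\E|Z_s|\le C\sqrt s$ therefore give
\[
\limsup_{\eps,\tilde\eps\to0}\E|Z_\tau|\le C\sqrt s+\frac1n+\frac{C_R}n\int_s^T\lambda_R(t)\,dt .
\]
Moreover, $\E|Z_T-Z_\tau|\le C\,\P(\tau<T)^{1/2}\le CR^{-1/2}$. Let $n\to\infty$, then $R\to\infty$ and $s\to0$. This shows that $S^\eps_T$ is a Cauchy sequence in $L^1(\P)$, and hence in $L^2(\P)$ by the bound on fourth moments.

By Doob's inequality there is a continuous martingale $S$, adapted to the completed filtration of $(W,V)$, with $\E[\sup_t|S^\eps_t-S_t|^2]\to0$. Since $\sup_t|X_t^\eps|$ is bounded in $L^1(\P)$, the process $S$ is strictly positive, and $X^\eps\to X=\log S$ uniformly in probability.

\subsubsection{Identification of the limit}

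By \eqref{eq:occ} and the continuity of $L$ in $x$, we have $L^\eps(t,X^\eps_t)\to L(t,X_t)$ in $dt\otimes\P$-measure. These processes are bounded, so we can pass to the limit in both integrals in \eqref{eq:X}. Thus $X$ solves \eqref{eq:X} with the function $L$.

Theorem \ref{thm:approx} gives $P^X=P^Y$, which is (i). For every test function $\chi$,
\[
\iint\chi g=\lim_{\eps\to0}\E\int_0^TV_t\,\chi(t,X_t^\eps)\,dt=\E\int_0^TV_t\,\chi(t,X_t)\,dt .
\]
As $X_t$ has the density $q(t,\cdot)$, this means that $g(t,x)/q(t,x)=\E[V_t|X_t=x]$ for almost all $(t,x)$. Together with \eqref{eq:defL} this proves (ii).

The Sobolev bound in (iii) was shown above. For pathwise uniqueness, apply the argument of the previous section to two solutions of \eqref{eq:X} with the same function $L$. The terms involving $L^\eps-L$ are then absent, and we obtain $Z_T=0$. Since $Z$ is a continuous martingale, the two solutions coincide. \qed

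\end{document}
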